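\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\| #1 \right\|}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Generic gradient blow-up for superquadratic BSDEs\\ with exit times and their Dirichlet problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider BSDEs that are stopped when a Brownian motion leaves a bounded domain and whose driver
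$g$ is convex and grows like $|z|^p$, $p>2$, together with the Dirichlet problem for
$$
u_t=\Delta u+g(x,\nabla u).
$$
The gradient of $u$, and with it the process $Z$, can explode at a finite time $T^*$. We describe
this explosion in every dimension, for every $p>2$ and in every smooth bounded domain. Either
$\norm{\nabla u(t)}_\infty$ is asymptotic to a multiple of $(T^*-t)^{-1/(p-2)}$, or it is at least
of order $(T^*-t)^{-2/(p-2)}$. The first case occurs for an open and dense set of exploding data and
for all solutions that increase in time near the boundary. Generically, the explosion takes place at
a single point. In the first case, $T^*$ is exactly the largest horizon for which the BSDE has a
bounded solution.
\end{abstract}

\section{Introduction}

The subject of this paper is the backward stochastic differential equation (BSDE)
\begin{equation}\label{bsde}
Y_t=h(X_\tau)+\int_{t\wedge\tau}^\tau g(X_s,Z_s)\,ds-\int_{t\wedge\tau}^\tau Z_s\,dX_s,
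\qquad 0\le t\le T,
\end{equation}
where $X_t=x+\sqrt2\,W_t$ for an $n$-dimensional Brownian motion $W$, and $\tau$ is the minimum of $T$
and the exit time of $X$ from a bounded domain $\cO$. After reversing time, it corresponds to the PDE
\begin{equation}\label{pde}
u_t=\Delta u+g(x,\nabla u)\ \text{ in }\cO\times(0,\infty),\qquad
u=h\ \text{ on }(\bar\cO\times\{0\})\cup(\partial\cO\times(0,\infty)).
\end{equation}
Drivers of at most quadratic growth are covered by Kobylanski \cite{Kob}. Delbaen et al.\ \cite{DHB}
found that superquadratic BSDEs can be unsolvable for bounded terminal conditions. Cheridito and Nam
\cite{CN} obtained solutions with bounded $Z$, whatever the growth of the driver, when the terminal
condition has a bounded Malliavin derivative. In Section 5 of \cite{CN} they apply this to exit times.
As they point out, $X_\tau$ is typically not Malliavin differentiable, and their sufficient condition
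requires, among other things, that $\nabla h$ vanish on $\partial\cO$. Without such a condition, $Z$
need not stay bounded, however smooth $h$ is. We determine what happens instead.

For the model driver $g=|z|^p$, $p>2$, the phenomenon is known as gradient blow-up. The solution of
\eqref{pde} remains bounded, but for large data its gradient explodes on $\partial\cO$ at a finite time
$T^*$; see Souplet \cite{Sou}, Souplet and Zhang \cite{SZ} and Section 40 of Quittner and Souplet
\cite{QS}. The two basic questions are how fast and where this happens.

The bound $\norm{\nabla u(t)}_\infty\ge c(T^*-t)^{-1/(p-2)}$ holds in all dimensions; see Porretta and
Souplet \cite{PS20}. For $n=1$, Guo and Hu \cite{GH} proved the matching upper bound for
time-increasing solutions, and faster rates were found in \cite{PS20} and \cite{AS}. Mizoguchi and
Souplet \cite{MS} then showed that for $n=1$ the possible rates are $(T^*-t)^{-k/(p-2)}$,
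$k=1,2,\dots$, and that only $k=1$ is stable. Their proof counts intersections of solutions, a tool
that is not available for $n\ge2$. Apart from the radial case, the best result we know in higher
dimensions is due to Attouchi and Souplet \cite{AS} and concerns time-increasing solutions. It gives
the sharp rate for $p<3$ in convex domains and for $p=3$ in a ball, and an almost sharp rate for
$p\le3$ in general domains. To our knowledge, no upper bound was known for nonradial solutions if $p>3$
or if they are not monotone in time. Solutions exploding at a single point were constructed by Li and
Souplet \cite{LS} and Esteve \cite{Est} for $n=2$, under symmetry and monotonicity assumptions. We are
not aware of an example with $n\ge3$. The boundary condition may or may not be lost after $T^*$; see
Barles and Da Lio \cite{BD} and Porretta and Souplet \cite{PS17}. Filippucci et al.\ \cite{FPS} proved
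that the second possibility is exceptional, and they identified the normal profile of the singularity.

Here we answer both questions for generic data, with no restriction on $n$, $p>2$ or the shape of
$\cO$. We also settle the time-increasing case and prove that no solution has a rate with exponent
strictly between $1/(p-2)$ and $2/(p-2)$. We do not give an upper bound on the rate of the exceptional
solutions. The main observation is that, up to a small error, the boundary quantity
$(\partial_\nu u)^{2-p}$ is an \emph{affine} function of an interior value of $u$. It therefore inherits
approximate concavity, in the data and in time, from the convexity of $g$.

Section \ref{sec:results} contains the statements. In Section \ref{sec:layer} we prove that the
tangential derivatives of $u$ stay bounded and deduce the observation above. The Bernstein estimate
used there is that of \cite{SZ}, and the comparison with one-dimensional steady states goes back to
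the works just cited; related estimates on the normal profile appear in \cite{AS,FPS}. Section
\ref{sec:rates} treats the rates. The idea of obtaining generic behavior from a monotone family of
solutions is familiar from the obstacle problem; see Figalli et al.\ \cite{FRS}. In Section
\ref{sec:point} we derive single-point blow-up from backward uniqueness and Mazur's theorem on convex
sets. Section \ref{sec:bsde} returns to the BSDE.

\section{Explosion of the gradient and the maximal horizon of the BSDE}
\label{sec:results}

We make the following assumptions.
\begin{itemize}
\item[(A1)] $\cO\subset\R^n$ is bounded, open and connected with $C^\infty$ boundary, and
$h_0\in C^\infty(\bar\cO)$.
\item[(A2)] $g:\bar\cO\times\R^n\to\R$ is convex in $z$ and, for some $\alpha>0$, of class
$C^{2,\alpha}$ on bounded sets.
\item[(A3)] There are constants $p>2$, $q\in[0,p)$ and $K$ such that
$$
\big|g(x,z)-|z|^p\big|\le K(1+|z|^q)\quad\text{and}\quad|g_x(x,z)|\le K(1+|z|^p).
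$$
\end{itemize}
An example is $g(x,z)=|z|^p+g_1(x)\cdot z+g_2(x)$ with smooth $g_1,g_2$. Let $\cX$ be the set of all
$h\in C^1(\bar\cO)$ with $h=h_0$ on $\partial\cO$, endowed with the $C^1$ distance, and $\cX_0$ the
corresponding space for $h_0=0$. We write $\delta(x)$ for the distance from $x$ to $\partial\cO$ and
$\nu$ for the inner unit normal.

We use the standard local theory; see Sections 35 and 40 of \cite{QS}, and \cite{LSU}. For $h\in\cX$,
the problem \eqref{pde} has a unique maximal solution
$$
u\in C([0,T^*);C^1(\bar\cO))\cap C^{2,1}(\bar\cO\times(0,T^*)),\qquad T^*=T^*(h)\in(0,\infty].
$$
If $T^*<\infty$, then $\norm{\nabla u(t)}_\infty\to\infty$ as $t\uparrow T^*$. For each $t$, the set
$\{h:T^*(h)>t\}$ is open, and on it $u(t)$ depends continuously on $h$ in $C^1$. For every $A>0$ there is
a $t_0>0$ such that $T^*>4t_0$ whenever $\norm h_{C^1}\le A$. Uniformly in these $h$, the gradient is
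bounded on $[0,4t_0]$, and by Schauder estimates, so are $u_t$, $u_{tt}$ and $D^2u$ on $[t_0,4t_0]$.

\begin{definition}
Let $T^*(h)<\infty$. The blow-up set $\Sigma(h)$ consists of the points $y\in\bar\cO$ such that
$\nabla u$ is unbounded in every neighborhood of $(y,T^*)$. We call $h$ nondegenerate if there is an
$\ell\in(0,\infty)$ with
\begin{equation}\label{rate1}
\norm{\nabla u(t)}_\infty\sim\big((p-2)\,\ell\,(T^*-t)\big)^{-1/(p-2)}\quad\text{as }t\uparrow T^*,
\end{equation}
and degenerate otherwise. The set of nondegenerate $h\in\cX$ is denoted by $\cN$.
\end{definition}

\begin{theorem}\label{thmmain}
Under {\rm(A1)--(A3)} the following hold.
\begin{itemize}
\item[{\rm a)}] If $h$ is degenerate, there is a $c>0$ such that
$\norm{\nabla u(t)}_\infty\ge c(T^*-t)^{-2/(p-2)}$ for all $t$ close to $T^*$.
\item[{\rm b)}] If $T^*<\infty$ and $u_t\ge0$ on $\{\delta<r\}\times(T^*-r,T^*)$ for some $r>0$, then $h$
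is nondegenerate.
\item[{\rm c)}] $\cN$ is open in $\cX$, and $T^*$ is continuous on $\cN$. For all $h\in\cX$ and
$\varphi\in\cX_0\setminus\{0\}$ with $\varphi\ge0$, the set of $\lambda\in\R$ for which
$h+\lambda\varphi$ is degenerate has Hausdorff dimension at most $1/2$. Moreover, $\cN$ is dense in
$\{T^*<\infty\}$.
\item[{\rm d)}] For all $h$ in a dense $G_\delta$ subset of $\cN$, the set $\Sigma(h)$ is a single point.
\end{itemize}
\end{theorem}

By a solution of \eqref{bsde} we mean a pair $(Y,Z)$ of processes, predictable in the augmented
filtration of $W$, such that $Y$ is continuous, $Z=0$ after $\tau$, $\int_0^\tau|Z_t|^p\,dt<\infty$
almost surely and \eqref{bsde} holds.

\begin{theorem}\label{thmbsde}
Assume {\rm(A1)--(A3)}, and let $x\in\cO$ and $h\in\cX$.
\begin{itemize}
\item[{\rm a)}] For $T<T^*$, the BSDE \eqref{bsde} has a unique solution with bounded $Z$, and
$\norm Z_\infty=\max_{t\le T}\norm{\nabla u(t)}_\infty$.
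\item[{\rm b)}] Let $h\in\cN$. Then $\norm Z_\infty\sim((p-2)\ell(T^*-T))^{-1/(p-2)}$ as $T\uparrow T^*$.
For $T\le T^*$ the BSDE has a solution with bounded $Y$. For $T>T^*$ it has no solution for which $Y$ is
bounded from below.
\end{itemize}
In particular, for all $h$ in an open and dense subset of $\cX$, either there is a solution with bounded
$Z$ for every horizon, or the conclusions of {\rm b)} hold.
\end{theorem}

\begin{remark}
The exponent in Theorem \ref{thmmain}.a) is optimal, since it is attained for $n=1$ \cite{PS20,MS}.
Parts c) and d) cannot hold for all exploding data. For $g=|z|^p$ and $h_0=0$, every domain carries
solutions that blow up without losing the boundary condition \cite{PS17}, and these are degenerate by
Lemma \ref{lemloss} below. Radial solutions in a ball blow up on the whole sphere.
\end{remark}

For the proofs, replace $u$ by $u-h_0$ and $g$ by $g(x,z+\nabla h_0)+\Delta h_0$, and correspondingly
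$(Y,Z)$ by $(Y-h_0(X),Z-\nabla h_0(X))$ up to time $\tau$. This preserves (A2) and (A3), possibly with a
larger $q<p$. So from now on we assume $h_0=0$ and $p-1/2\le q<p$, and we set
$$
\beta:=\frac1{p-1},\qquad\gamma:=\beta(p-q)\in(0,\beta/2].
$$
Note that $\beta p=1+\beta$.

\section{The boundary layer}
\label{sec:layer}

Fix $A,S>0$, and let $t_0$ be as above. We call $u$ \emph{admissible} if $\norm h_{C^1}\le A$, and we only
consider times $t<T^*\wedge S$. Unless stated otherwise, positive constants depend only on $\cO$, $g$, $A$
and $S$. Fix $r_0>0$ such that $\delta$ is smooth on $\{\delta\le2r_0\}$. Let $\rho$ solve
$-\Delta\rho=1$ in $\cO$ with $\rho=0$ on $\partial\cO$. Then $c\delta\le\rho\le C\delta$ and
$\rho+|\nabla\rho|^2\ge c$. By convexity and (A3),
\begin{equation}\label{gprop}
\begin{gathered}
g\ge\tfrac12|z|^p-C,\qquad|g_z|\le C(1+|z|^{p-1}),\\
g-z\cdot g_z\le2g(x,z/2)-g(x,z)\le C-c|z|^p.
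\end{gathered}
\end{equation}
Since $g$ does not depend on $u$, the comparison principle holds for classical sub- and supersolutions
that are continuous up to the parabolic boundary. Since $g$ is convex, \emph{convex combinations of
supersolutions are supersolutions}. The operator obtained by linearizing at $u$ is
$$
\cL w:=w_t-\Delta w-b\cdot\nabla w,\qquad b:=g_z(x,\nabla u).
$$

\begin{lemma}\label{lembasic}
Admissible solutions have the following properties.
\begin{itemize}
\item[{\rm(i)}] $-C\rho\le u\le C$.
\item[{\rm(ii)}] $|u_t|\le C$ for $t\ge t_0$, and $u+Ct^2$ is convex in $t$ for $t\ge2t_0$.
\item[{\rm(iii)}] $|\nabla u|\le C\rho^{-\beta}$, $|u|\le C\rho^{1-\beta}$ and $|b|\le C\rho^{-1}$.
\item[{\rm(iv)}] $\norm{\nabla u(t)}_\infty\le C\vee\sup_{s\le t}\max_{\partial\cO}\partial_\nu u(\cdot,s)$.
If $T^*<S$ and $\partial_\nu u$ is bounded from above near $(y,T^*)$, $y\in\partial\cO$, then
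$y\notin\Sigma(h)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), compare $u$ with $-C\rho$ and $C(1+t)$. The bound on $u_t$ follows by comparing $u$ with its time
shifts. For $0<s\le t_0$, the function $\frac12(u(x,t+s)+u(x,t-s))+Cs^2$ is a supersolution. It dominates
$u$ on the lateral boundary and, by the bound on $u_{tt}$, at time $2t_0$. So it dominates $u$ afterwards,
which proves (ii).

For (iii) and (iv) we may assume $t\ge t_0$. The equation gives $|\Delta u|\ge\frac12|\nabla u|^p-C$.
Hence $v:=|\nabla u|^2$ satisfies
$$
\cL v=-2|D^2u|^2+2g_x\cdot\nabla u\le C-cv^p.
$$
Let $\omega\in C^\infty(\bar\cO)$ and $M\ge1$. Suppose that $v<M\omega^{-2\beta}$ at all points of the
parabolic boundary of $\cO\times(t_0,t)$ where $\omega>0$. At a first interior point of equality one would
have $|b|\le C_\omega M^{(p-1)/2}\omega^{-1}$, and therefore
$$
-C_\omega M^{(p+1)/2}\omega^{-2-2\beta}\le\cL v\le C-cM^p\omega^{-2-2\beta}.
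$$
This is impossible if $M$ exceeds a constant $M_\omega$. For such $M$ we conclude that
$v<M\omega^{-2\beta}$ throughout $\{\omega>0\}$. The choice $\omega=\rho$ yields the first estimate in
(iii), and the other two follow from it. On $\partial\cO$ one has $|\nabla u|=|\partial_\nu u|$ and
$\partial_\nu u\ge-C$. So (iv) follows by choosing $\omega=1$ and $\omega=r^2-|x-y|^2$ with $r$ small.
\end{proof}

The next lemma shows that only the normal derivative can explode.

\begin{lemma}\label{lemtan}
For admissible $u$ there is a function $\chi$ with $0\le\chi\le C$ and $\cL\chi\ge\rho^{-1-\beta}$. Moreover,
\begin{equation}\label{tan}
|u(x,t)-u(x',t)|\le C|x-x'|\quad\text{if }\delta(x)=\delta(x')\le r_0\text{ and }t\ge t_0.
\end{equation}
\end{lemma}

\begin{proof}
We have
$-\Delta\rho^{1-\beta}=(1-\beta)(\rho+\beta|\nabla\rho|^2)\rho^{-1-\beta}\ge c\rho^{-\beta p}$. By
\eqref{gprop} and Young's inequality,
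$$
|b\cdot\nabla\rho^{1-\beta}|\le C(1+|\nabla u|^{p-1})\rho^{-\beta}
\le\tfrac c2\rho^{-\beta p}+C(1+|\nabla u|^p).
$$
On the other hand, $\cL(-u)=\nabla u\cdot g_z-g\ge c|\nabla u|^p-C$. So one can take
$\chi=M_1\rho^{1-\beta}-M_2u+M_3(1+t)$ with $M_1,M_2,M_3$ successively chosen large.

Next, $|D^2u|\le C\rho^{-1-\beta}$ for $t\ge t_0$. This needs proof only for $t\ge2t_0$. Set
$r=(\delta(x)/2)\wedge\sqrt{t_0}$ and
$$
\tilde u(x',t'):=r^{\beta-1}\big(u(x+rx',t+r^2t')-u(x,t)\big),\qquad|x'|<1,\ -1<t'\le0.
$$
By Lemma \ref{lembasic}, $\tilde u$ and $\nabla\tilde u$ are uniformly bounded. Furthermore,
$\tilde u_{t'}-\Delta\tilde u=r^{1+\beta}g(x+rx',r^{-\beta}\nabla\tilde u)$, and the right side is a
uniformly bounded and Lipschitz function of $(x',\nabla\tilde u)$. Interior $L^s$ and Schauder estimates
give $|D^2\tilde u(0,0)|\le C$, as claimed.

Now let $\xi$ be a fixed smooth vector field on $\bar\cO$ that is tangent to $\partial\cO$. Then
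$\xi\cdot\nabla u$ vanishes on $\partial\cO$, and
$$
\cL(\xi\cdot\nabla u)=\xi\cdot g_x-2\sum_{i,j}\partial_j\xi^i\,\partial_{ij}u-\Delta\xi\cdot\nabla u
-\sum_i(b\cdot\nabla\xi^i)\partial_iu.
$$
Every term on the right is bounded by $C\rho^{-1-\beta}$. The maximum principle yields
$|\xi\cdot\nabla u|\le C(1+\chi)\le C$ for $t\ge t_0$. Apply this to fields that equal
$e_i-(e_i\cdot\nabla\delta)\nabla\delta$, $i=1,\dots,n$, on $\{\delta\le r_0\}$. It follows that the
gradient of $u$ along the level sets of $\delta$ is bounded. These level sets are uniformly smooth and $u$
is bounded, so \eqref{tan} holds.
\end{proof}

The one-dimensional steady states of the model equation are given by
$$
U(r):=\frac{((p-1)r)^{1-\beta}}{p-2},\qquad U_a(r):=U(r+a)-U(a),\quad a>0.
$$
They satisfy $U'(r)=((p-1)r)^{-\beta}$, $-U''=(U')^p$ and $0\le U_a\le U$.

\begin{proposition}\label{proplayer}
There is a $d_0>0$ such that for admissible $u$, $y\in\partial\cO$, $t\ge2t_0$ and $0<a\le d\le d_0$,
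\begin{align*}
\partial_\nu u(y,t)\ge U'(a)\quad&\Longrightarrow\quad u(y+d\nu(y),t)\ge U_a(d)-Cd^{1-\beta+\gamma},\\
\partial_\nu u(y,t)\le U'(a)\quad&\Longrightarrow\quad u(y+d\nu(y),t)\le U_a(d)+Cd^{1-\beta+\gamma}.
\end{align*}
\end{proposition}

\begin{proof}
Put $R:=d^{1-\beta/2}$ and $Q(x,s):=(|x-y|^2+t-s)/R^2$. We take $d_0$ so small that $d<R$, $d\le r_0$ and
$R^2\le t_0$. On the set $E:=\{(x,s):0<\delta(x)<d,\ s\le t,\ Q(x,s)<1\}$ consider
$$
W^\pm:=(1\mp\eta)U_a(\delta(x))\pm M_1d^{1-\beta}Q(x,s),\qquad\eta:=M_2d^\gamma.
$$
Here $M_1$ is such that $|u|+2U(\delta)\le M_1d^{1-\beta}$ on $\{\delta\le d\}$. The constant $M_2$ is
chosen below, and $d_0$ is then decreased so that $\eta\le1/2$.

On $E$ we have $P:=U_a'(\delta)\ge cd^{-\beta}$. Hence
$$
\frac{d^{1-\beta}}R\le Cd^\gamma P\qquad\text{and}\qquad
\frac{d^{1-\beta}}{R^2}+1+P+P^q\le Cd^\gamma P^p.
$$
It follows that $\nabla W^\pm=P((1\mp\eta)\nabla\delta+O(d^\gamma))$ and, by (A3),
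$$
W^\pm_s-\Delta W^\pm-g(x,\nabla W^\pm)=P^p\big((1\mp\eta)-(1\mp\eta)^p+O(d^\gamma)\big),
$$
where the constants in $O(d^\gamma)$ do not depend on $M_2$. Since $(1-\eta)-(1-\eta)^p\ge\eta/2$ and
$(1+\eta)-(1+\eta)^p\le-\eta$, we can fix $M_2$ so that $W^+$ is a supersolution and $W^-$ a subsolution.

On the parts $\{\delta=0\}$ and $\{Q=1\}$ of the parabolic boundary of $E$ one has $W^-\le u\le W^+$. On
the remaining part $\{\delta=d\}$, \eqref{tan} and the bound on $u_t$ give
$|u(x,s)-u(y+d\nu(y),t)|\le CR$. Both $R$ and $\eta U_a(d)$ are $O(d^{1-\beta+\gamma})$. So if
$u(y+d\nu(y),t)<U_a(d)-Cd^{1-\beta+\gamma}$ with $C$ large, then $u\le W^+$ on the whole parabolic
boundary, and hence in $E$. At $(y,t)$ the functions $u$, $W^+$ and $\nabla Q$ vanish. Therefore
$\partial_\nu u(y,t)\le(1-\eta)U'(a)<U'(a)$. This proves the first implication. The second follows in the
same way from $W^-$.
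\end{proof}

We measure the distance from explosion by
$$
\psi(y,t):=\frac{(\partial_\nu u(y,t))^{2-p}}{p-2}\in(0,\infty],\qquad
\Psi(t):=\min_{y\in\partial\cO}\psi(y,t),
$$
with $\psi:=\infty$ if $\partial_\nu u\le0$. Observe that $\partial_\nu u=U'(a)$ if and only if $\psi=U(a)$.
For small $\eps>0$ define $a_\eps$ by $U(a_\eps)=\eps$, and set
$$
d_\eps:=a_\eps^{1/(1+\gamma)},\qquad D_\eps(y,t):=U(d_\eps)-u(y+d_\eps\nu(y),t),\qquad
\kappa:=\frac{\beta\gamma}{(1-\beta)(1+\gamma)}.
$$
The quantity $D_\eps$ is affine in $u$.

\begin{corollary}\label{cormargin}
There are constants $C_1,\eps_0>0$ with $C_1\eps_0^\kappa\le1/8$ such that for admissible $u$,
$y\in\partial\cO$, $t\ge2t_0$ and $0<\eps\le\eps_0$,
\begin{equation}\label{margin}
\big|\psi(y,t)\wedge\eps-D_\eps(y,t)\wedge\eps\big|\le C_1\eps^{1+\kappa}.
\end{equation}
If $u,u',u''$ are admissible, $t,t',t''\ge2t_0$, $\theta\in[0,1]$, $e\ge0$ and
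$u(\cdot,t)\le\theta u'(\cdot,t')+(1-\theta)u''(\cdot,t'')+e$, then
\begin{equation}\label{concave}
\Psi(t)\ge\theta\big(\Psi'(t')\wedge\eps\big)-e-2C_1\eps^{1+\kappa},
\end{equation}
where $\Psi'$ belongs to $u'$.
\end{corollary}

\begin{proof}
Let $d=d_\eps\ge a_\eps$. Then $d^{1-\beta+\gamma}$ is a constant multiple of $\eps^{1+\kappa}$. For
$a\le a_\eps$,
$$
0\le U(a)-\big(U(d)-U_a(d)\big)=U(d+a)-U(d)\le a_\eps U'(d)\le Cd^{1-\beta+\gamma}.
$$
If $\psi\le\eps$, Proposition \ref{proplayer} with $U(a)=\psi$ gives $|D_\eps-\psi|\le C\eps^{1+\kappa}$.
If $\psi>\eps$, its second implication with $a=a_\eps$ gives $D_\eps\ge\eps-C\eps^{1+\kappa}$. This proves
\eqref{margin}. In the situation of the second claim, \eqref{margin} for $u'$ and $u''$ yields, at every $y$,
$$
D_\eps\ge\theta D_\eps'+(1-\theta)D_\eps''-e\ge\theta(\Psi'(t')\wedge\eps)-C_1\eps^{1+\kappa}-e.
$$
The right side is at most $\eps$, so \eqref{concave} follows from \eqref{margin} for $u$.
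\end{proof}

\section{Blow-up rates}
\label{sec:rates}

\subsection{The two regimes}

\begin{proposition}\label{proprate}
There is an $s_0>0$ such that for all admissible $u$ with $T^*<S$, the limit
$\ell:=\lim_{s\downarrow0}\Psi(T^*-s)/s$ exists in $[0,\infty)$, and
\begin{equation}\label{gap}
\Psi(T^*-s)\le2\ell s+Cs^2\quad\text{for }0<s\le s_0.
\end{equation}
\end{proposition}

\begin{proof}
Take $s_0\le t_0$. By Lemma \ref{lembasic}(iv), there are times $t_j\uparrow T^*$ with $\Psi(t_j)\to0$. For
large $j$ we have $u(\cdot,t_j)\le u(\cdot,T^*-s)+Cs$. So \eqref{concave} with $\theta=1$ and
$\eps=\Psi(T^*-s)\wedge\eps_0$ gives $\frac34\eps\le Cs$. After decreasing $s_0$, we conclude that
$\Psi(T^*-s)\le Cs\le\eps_0$ for $s\le s_0$.

Let $s/2\le s'<s\le s_0$ and $T^*-s'<t''<T^*$. Write $T^*-s'=\theta(T^*-s)+(1-\theta)t''$. By Lemma
\ref{lembasic}(ii),
$$
u(\cdot,T^*-s')\le\theta u(\cdot,T^*-s)+(1-\theta)u(\cdot,t'')+Cs^2.
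$$
Apply \eqref{concave} with $\eps=\Psi(T^*-s)$ and let $t''\uparrow T^*$, so that $\theta\to s'/s$. For
$G(s):=\Psi(T^*-s)/s$ this gives
\begin{equation}\label{iter}
G(s')\ge(1-Cs^\kappa)G(s)-Cs.
\end{equation}
The errors are summable along $s,s/2,s/4,\dots$. So, with a larger $C$ and a smaller $s_0$, \eqref{iter}
holds for all $0<s'<s\le s_0$, and $Cs_0^\kappa\le1/2$. Letting $s'\downarrow0$ and then $s\downarrow0$
shows that $\liminf G\ge\limsup G$. So $\ell$ exists, and \eqref{iter} with $s'\downarrow0$ gives \eqref{gap}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thmmain}.a)}\\
For $t$ near $T^*$ we have $\max_{\partial\cO}\partial_\nu u(\cdot,t)=((p-2)\Psi(t))^{-1/(p-2)}$. If
$\ell>0$, Lemma \ref{lembasic}(iv) yields \eqref{rate1}. If $\ell=0$, then \eqref{gap} gives the lower
bound in a), which excludes \eqref{rate1}. In particular, $h$ is degenerate exactly if $\ell=0$. \qed

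\subsection{Ordered solutions}

If $h'\le h$, then $u'\le u$ and $\partial_\nu u'\le\partial_\nu u$. So $\psi'\ge\psi$, and
$T^*(h')\ge T^*(h)$ by Lemma \ref{lembasic}(iv). We now make this quantitative.

We shall use the following standard fact. A nonnegative solution of $w_t=\Delta w+\tilde b\cdot\nabla w$
with $|\tilde b|\le M$ in a smooth domain dominates every solution of
$\underline w_t=\Delta\underline w-M|\nabla\underline w|$ with zero boundary values and smaller initial
value. Hence the lower bounds supplied by the strong maximum principle and Hopf's lemma depend on
$\tilde b$ only through $M$.

\begin{proposition}\label{propsep}
Let $u$ be admissible. For $\sigma\in(0,1]$, let $u^\sigma$ be the solution with initial value
$h-\sigma\rho$. Then
$$
\Psi^\sigma(t)\ge c\sigma\quad\text{for all }t<T^*(h)\wedge S.
$$
\end{proposition}

\begin{proof}
Enlarge $A$ so that all $u^\sigma$ are admissible. For $t\le2t_0$ their gradients are uniformly bounded,
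and there is nothing to prove.

We start with $\sigma=1$. Let $r\le r_0$ be small and $w:=-\delta^2/r$. On $\{\delta\le r\}$ we have
$|\nabla w|\le2$ and $-\Delta w\ge2/r-C$. So we can fix $r$ such that $w$ is a supersolution there. The
difference $u-u^1\ge0$ starts from $\rho$. It solves a linear equation whose drift is bounded on
$\{\delta\ge r/2\}$, by Lemma \ref{lembasic}(iii). Hence $u-u^1\ge c$ on $\{\delta=r\}$ for all
$t<T^*(h)\wedge S$. Since $u-w\le C$, and $u-w\le C\rho$ at $t=0$, there is a constant $\mu\in(0,1)$ such
that $u^1\le(1-\mu)u+\mu w$ on the parabolic boundary of the strip $\{\delta<r\}$. By comparison,
$u^1\le(1-\mu)u$ in the strip. With \eqref{margin} this gives, for $t\ge2t_0$ and small $\eps$,
$$
D^1_\eps\ge\mu U(d_\eps)+(1-\mu)D_\eps\ge\mu U(d_\eps)-C_1\eps^{1+\kappa}.
$$
As $U(d_\eps)/\eps\to\infty$ for $\eps\downarrow0$, we can fix $\eps$ such that the right side exceeds
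$\eps$. By \eqref{margin}, $\Psi^1\ge e_0$ for a constant $e_0\in(0,\eps_0]$.

By convexity, $u^{\sigma/2}\le\frac12u^\sigma+\frac12u$. So \eqref{concave} shows inductively that
$\Psi^{2^{-j}}\ge e_j$, where $e_{j+1}:=\frac12e_j(1-4C_1e_j^\kappa)$. Since $e_j\le2^{-j}e_0$ and
$4C_1e_j^\kappa\le1/2$, the product $\prod_j(1-4C_1e_j^\kappa)$ is positive. Thus $e_j\ge c2^{-j}$, and the
claim follows from the monotonicity in $\sigma$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thmmain}.b)}\\
In this proof, constants may depend on $u$. We may assume $r\le r_0\wedge T^*$. Let $V$ be a connected
component of $\{0<\delta<r\}$ and $\Gamma$ the adjacent component of $\partial\cO$. It suffices to show that
$\psi(y,t)\ge c(T^*-t)$ for $y\in\Gamma$ and $t$ near $T^*$. This is clear if $u_t$ vanishes identically in
$V\times(T^*-r,T^*)$.

Otherwise, since $\cL u_t=0$, the strong maximum principle shows that $u_t>0$ in $V\times[t_1,T^*)$ for some
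$t_1<T^*$. Put $V':=V\cap\{\delta<r/2\}$ and $s_1:=(T^*-t_1)/2$. Hopf's lemma gives $u_t\ge c\rho$ on
$V'\times[t_1,t_1+s_1]$. Since $b$ is bounded on $\{\delta\ge r/4\}$ up to time $T^*$, also $u_t\ge c$ on
$(V\cap\{\delta=r/2\})\times[t_1,T^*)$.

For $0<s\le s_1$, let $v$ be the solution started at time $t_1$ from $u(\cdot,t_1+s)-\sigma\rho$, where
$\sigma=c's$. By comparison, $v(\cdot,t)\ge u(\cdot,t+s)-\sigma\norm\rho_\infty$. So if $c'$ is small, then
$u\le v$ on the parabolic boundary of $V'\times(t_1,T^*-s)$, and hence inside. The functions
$u(\cdot,t_1+s)$ are bounded in $C^1$, uniformly in $s$. Therefore Proposition \ref{propsep}, applied to
$v$, gives $\psi(y,t)\ge cs$ for $y\in\Gamma$ and $t_1\le t<T^*-s$. Now take $s=(T^*-t)/2$. \qed

\bigskip
\noindent{\bf Proof of Theorem \ref{thmmain}.c)}\\
Let $h\in\cN$, $A>\norm h_{C^1}$ and $S=T^*+1$, where $T^*=T^*(h)$. For small $s>0$ put
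$$
t_1:=T^*-s,\qquad t_2:=T^*-s/4,\qquad t_3:=T^*+s/2,
$$
so that $t_2=(t_1+t_3)/2$. If $s$ is small and $h'$ is close enough to $h$, then $T^*(h')>t_2$,
$\Psi'(t_1)\ge\frac45\ell s$ and $\Psi'(t_2)\le\frac13\ell s$. If $T^*(h')>t_3$, then Lemma
\ref{lembasic}(ii) and \eqref{concave}, with $\theta=1/2$ and $\eps=\frac45\ell s$, would give
$$
\tfrac13\ell s\ge\tfrac25\ell s-Cs^2-C(\ell s)^{1+\kappa},
$$
which is false for small $s$. So $t_2<T^*(h')\le t_3$. If $h'$ were degenerate, \eqref{gap} would give
$\frac45\ell s\le Cs^2$, which is again false for small $s$. Hence $\cN$ is open and $T^*$ is continuous on it.

Now let $h\in\cX$ be arbitrary, and write $u_\lambda$, $T_\lambda$, $\Psi_\lambda$ for the objects belonging
to $h+\lambda\varphi$. Since $T_\lambda$ is nonincreasing, $\{\lambda:T_\lambda<\infty\}$ is a countable
union of compact intervals $I$. Fix one of them, choose $A$ and $S$ such that $u_\lambda$ is admissible and
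$T_\lambda<S$ for all $\lambda\in I$, and let constants depend also on $\varphi$ and $I$. For
$\lambda<\lambda'$ in $I$, the function $(u_{\lambda'}-u_\lambda)/(\lambda'-\lambda)$ starts from $\varphi$
and solves a linear equation with uniformly bounded drift on $[0,t_0]$. Hence
$$
u_\lambda(\cdot,t_0)\le u_{\lambda'}(\cdot,t_0)-c(\lambda'-\lambda)\rho.
$$
Proposition \ref{propsep}, with $t_0$ as initial time, gives $\Psi_\lambda(t)\ge c(\lambda'-\lambda)$ for
$t_0\le t<T_{\lambda'}$. If $h+\lambda\varphi$ is degenerate, then
\begin{equation}\label{sqrt}
\lambda'-\lambda\le C(T_\lambda-T_{\lambda'})^2.
\end{equation}
Indeed, for $T_\lambda-T_{\lambda'}<s_0$ this follows from \eqref{gap} by letting $t\uparrow T_{\lambda'}$,
and otherwise it holds because $I$ is bounded. By \eqref{sqrt}, any degenerate parameters
$\lambda_1<\dots<\lambda_N$ in $I$ satisfy $\sum_i\sqrt{\lambda_{i+1}-\lambda_i}\le C$. So an $r$-separated
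set of such parameters has at most $1+Cr^{-1/2}$ elements, which proves the bound on the dimension.

Finally, if $T^*(h)<\infty$, then $T^*(h+\lambda\rho)<\infty$ for all $\lambda>0$, and
$h+\lambda\rho\in\cN$ for almost all of them. So $\cN$ is dense in $\{T^*<\infty\}$. \qed

\section{Single-point blow-up}
\label{sec:point}

Let $u$ be admissible with $T^*<S$. By Lemma \ref{lembasic}, $\Sigma(h)$ is a nonempty compact subset of
$\partial\cO$, and $u$ and $D_\eps$ extend continuously to $t=T^*$.

\begin{lemma}\label{lemset}
A point $y\in\partial\cO$ is in $\Sigma(h)$ if and only if $D_\eps(y,T^*)\le C_1\eps^{1+\kappa}$ for all
$\eps\le\eps_0$. If $h_j\to h\in\cN$, $y_j\in\Sigma(h_j)$ and $y_j\to y$, then $y\in\Sigma(h)$.
\end{lemma}

\begin{proof}
If $y\in\Sigma(h)$, Lemma \ref{lembasic}(iv) provides points $(y_j,t_j)\to(y,T^*)$ at which $\psi$ tends
to $0$. The inequality follows from \eqref{margin}, because $C_1\eps^{1+\kappa}<\eps$. Conversely, the
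inequality and \eqref{margin} give $\limsup_{t\uparrow T^*}\psi(y,t)\le2C_1\eps^{1+\kappa}$ for all
$\eps\le\eps_0$. So $\partial_\nu u(y,t)\to\infty$.

For the last claim, choose $A$ and $S$ that work for $h$ and all $h_j$ with $j$ large. We have
$T^*(h_j)\to T^*(h)$, and $|u_j-u|\le\norm{h_j-h}_\infty$ as long as both solutions exist. Together with the
bound on the time derivatives, this shows that the inequality passes to the limit.
\end{proof}

For $\varphi\in\cX_0$, let $w^\varphi$ solve $\cL w=0$ on $\cO\times(0,T^*)$ with zero boundary values and
initial value $\varphi$. Then $|w^\varphi|\le\norm\varphi_\infty$. If $u'$ is the solution of \eqref{pde}
with initial value $h+\varphi$, convexity gives $\cL(u'-u)\ge0$. So as long as both solutions exist,
\begin{equation}\label{tangent}
u'-u\ge w^\varphi.
\end{equation}

We use the following backward uniqueness theorem; see Bardos and Tartar \cite{BT} and Ghidaglia \cite{Ghi}.
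Let $\mathcal A$ be a positive self-adjoint operator on a Hilbert space $H$, and let
$m\in L^2(0,s;D(\mathcal A))\cap H^1(0,s;H)$ satisfy
$\norm{m'+\mathcal Am}_H\le C\|\mathcal A^{1/2}m\|_H$ almost everywhere. If $m(s)=0$, then $m\equiv0$.

\begin{lemma}\label{lemdense}
For $0<s<T^*$, the set $\{w^\varphi(\cdot,s):\varphi\in\cX_0\}$ is dense in the space $C_0(\cO)$ of
continuous functions on $\bar\cO$ that vanish on $\partial\cO$.
\end{lemma}

\begin{proof}
The drift $b$ is bounded on $[0,s]$. Let $0<s'<s$, and suppose that $m_1\in L^2(\cO)$ is orthogonal to all
$w^\varphi(\cdot,s')$. Let $m\in L^2(0,s';H^1_0)\cap H^1(0,s';H^{-1})$ solve the adjoint problem
$$
-m_t=\Delta m-\operatorname{div}(bm),\qquad m(s')=m_1.
$$
Then $\int_\cO mw^\varphi\,dx$ is constant in time, and so $m(0)=0$. Moreover,
$\norm{m_t+\Delta m}_{H^{-1}}\le C\norm m_{L^2}$. Reverse time and apply backward uniqueness with
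$H=H^{-1}(\cO)$ and $\mathcal A=-\Delta$, for which $D(\mathcal A)=H^1_0$ and $D(\mathcal A^{1/2})=L^2$. This
gives $m_1=0$. So the functions $w^\varphi(\cdot,s')$ are dense in $L^2(\cO)$. The solution operator of
$\cL$ from time $s'$ to time $s$ maps $L^2(\cO)$ continuously into $C_0(\cO)$, and on $C_0(\cO)$ it converges
strongly to the identity as $s'\uparrow s$. The lemma follows.
\end{proof}

\begin{proposition}\label{propsupport}
Assume that $\Sigma(h)$ contains two points $y_1\ne y_2$. Then there are linearly independent continuous
linear functionals $\mu_1,\mu_2$ on $\cX_0$ such that $\mu_i(\varphi)\le0$ whenever $T^*(h+\varphi)>T^*(h)$.
\end{proposition}

\begin{proof}
Enlarge $A$ so that the solutions $u^\sigma$ of Proposition \ref{propsep} are admissible. Fix $i$, take
$\eps_j\downarrow0$, and set
$$
x_j:=y_i+d_{\eps_j}\nu(y_i),\qquad t_j:=T^*-\eps_j^{1+\kappa}.
$$
Since $\cX_0$ is separable, we can pass to a subsequence such that
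$\mu_i(\varphi):=\lim_jw^\varphi(x_j,t_j)$ exists for all $\varphi\in\cX_0$. If $T^*(h+\varphi)>T^*(h)$, then
both $u(x_j,t_j)$ and $u'(x_j,t_j)$ tend to $0$, by Lemma \ref{lembasic}(iii). So $\mu_i(\varphi)\le0$ by
\eqref{tangent}.

We show next that $\mu_i(\rho)>0$. Lemma \ref{lemset} and the bound on $u_t$ give
$D_{\eps_j}(y_i,t_j)\le C\eps_j^{1+\kappa}$. Let $\sigma=\eps_j$. By Proposition \ref{propsep} and
\eqref{margin}, $D^\sigma_{\eps_j}(y_i,t_j)\ge c\eps_j-C_1\eps_j^{1+\kappa}$. Now \eqref{tangent} with
$\varphi=-\sigma\rho$ yields
$$
\eps_jw^\rho(x_j,t_j)\ge(u-u^\sigma)(x_j,t_j)=(D^\sigma_{\eps_j}-D_{\eps_j})(y_i,t_j)
\ge c\eps_j-C\eps_j^{1+\kappa}.
$$
Hence $\mu_i(\rho)\ge c$.

It remains to find a $\varphi$ with $\mu_1(\varphi)>0>\mu_2(\varphi)$. Choose smooth functions
$\omega_1,\omega_2\ge0$ on $\bar\cO$ with $\omega_1+\omega_2=1$ and $\omega_i=0$ near $y_i$. From here on,
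constants may depend on them. For every $\eta>0$, Lemma \ref{lembasic}(iii) gives
$|\cL\omega_i|\le C\rho^{-1}\le\eta\rho^{-1-\beta}+C_\eta$. With $\chi$ from Lemma \ref{lemtan} and
$0<s<T^*$, the functions
$$
\Omega_i:=\omega_i+\eta\chi+C_\eta(t-s)
$$
therefore satisfy $\cL\Omega_i\ge0$ and $\Omega_i\ge\omega_i$ for $t\ge s$. By Lemma \ref{lemdense}, there is a
$\varphi\in\cX_0$ with $|w^\varphi-(\omega_2-\omega_1)w^\rho|\le\eta$ at time $s$. Since
$0\le w^\rho\le\norm\rho_\infty$, the inequalities
$$
w^\rho-\eta-2\norm\rho_\infty\Omega_1\le w^\varphi\le-w^\rho+\eta+2\norm\rho_\infty\Omega_2
$$
hold at time $s$ and on the lateral boundary. By the maximum principle, they hold for all $t\in[s,T^*)$.
Evaluating them along the two sequences gives
$$
\min\{\mu_1(\varphi),-\mu_2(\varphi)\}\ge c-C\eta-CC_\eta(T^*-s).
$$
This is positive if first $\eta$ and then $T^*-s$ are chosen small.
\end{proof}

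\noindent{\bf Proof of Theorem \ref{thmmain}.d)}\\
By Lemma \ref{lemset}, the sets $\{h\in\cN:\operatorname{diam}\Sigma(h)<1/k\}$, $k\ge1$, are open. So their
intersection is a $G_\delta$ set, and we only have to show that it is dense in $\cN$. Let $h\in\cN$ and
$$
\cG:=\{k\in\cX_0:T^*(k)>T^*(h)\}.
$$
This set is open. It is also convex. Indeed, the solution starting from a convex combination of two data lies
below the same combination of the two solutions, and so Lemma \ref{lembasic}(iv) prevents it from blowing up
while both exist. By Proposition \ref{propsep} and Lemma \ref{lembasic}(iv), $h-\sigma\rho\in\cG$ for all
$\sigma\in(0,1]$. Hence $h\in\partial\cG$.

Mazur's theorem \cite{Maz} states that for a nonempty open convex subset of a separable Banach space, the
boundary points with exactly one supporting hyperplane are dense in the boundary. Let $h'\in\partial\cG$ be
such a point. If it is close to $h$, then $h'\in\cN$. Since $T^*$ is continuous on $\cN$, we have
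$T^*(h')=T^*(h)$. If $\Sigma(h')$ contained two points, Proposition \ref{propsupport} would produce two
different hyperplanes supporting $\cG$ at $h'$. So $\Sigma(h')$ is a single point. \qed

\section{Loss of boundary values and non-existence for the BSDE}
\label{sec:bsde}

Define
$$
g_k(x,z):=\min_{z'}\big(g(x,z')+k|z-z'|\big),\qquad k\ge1.
$$
These drivers are convex and $k$-Lipschitz in $z$, and they are Lipschitz in $x$ because the minimizers lie in
a bounded set. They increase to $g$ and agree with $g$ where $|g_z|\le k$. The solutions $u_k$ of \eqref{pde}
with driver $g_k$ exist for all times and increase in $k$. On every compact subinterval of $[0,T^*)$ they
coincide with $u$ for large $k$. Let $\bar u:=\lim_ku_k$ on $\cO\times[0,\infty)$. Each $u_k$ is a subsolution
of \eqref{pde}, so $\bar u$ lies below the global viscosity solution of \cite{BD}.

\begin{lemma}\label{lemloss}
The function $\bar u$ extends continuously to $\bar\cO\times[t_0,\infty)$. If $h\in\cN$ and $y\in\Sigma(h)$, then
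$$
\ell s-Cs^2\le\bar u(y,T^*+s)\le Cs\quad\text{for }0\le s\le1.
$$
\end{lemma}

\begin{proof}
The proofs of parts (i) and (ii) of Lemma \ref{lembasic} use only comparison, convexity and the behavior on
$[0,4t_0]$. So their conclusions hold, up to any fixed time $S$, for $u_k$ with $k$ large, and hence for
$\bar u$. For fixed $t\in[t_0,S)$ we have $-\Delta u_k\ge g_k(x,\nabla u_k)-C$. By \eqref{gprop} and the
stability of viscosity supersolutions under increasing limits, $\bar u(\cdot,t)$ is a bounded lower
semicontinuous viscosity supersolution of $-\Delta v=\frac12|\nabla v|^p-C$. Capuzzo Dolcetta et al.\
\cite{CLP} proved that for $p>2$, bounded upper semicontinuous viscosity subsolutions of
$-\Delta v+|\nabla v|^p=C$ in a smooth bounded domain are H\"older continuous up to the boundary, with a norm
controlled by $C$ and $\norm v_\infty$. This applies to a negative multiple of $\bar u(\cdot,t)$ and proves the
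first claim.

Now let $h\in\cN$ and $S>T^*+1$. By Lemma \ref{lembasic}(iii), $\bar u(\cdot,T^*)=0$ on $\partial\cO$. So the
upper bound follows from the Lipschitz continuity in time. For small $r>0$ put $\eps:=\Psi(T^*-r)$ and
$x_r:=y+d_\eps\nu(y)$. By \eqref{margin} and Lemma \ref{lemset},
$$
\bar u(x_r,T^*)-\bar u(x_r,T^*-r)=D_\eps(y,T^*-r)-D_\eps(y,T^*)\ge\eps-2C_1\eps^{1+\kappa}=(\ell+o(1))r.
$$
Since $\bar u+Ct^2$ is convex in $t$, it follows that
$$
\frac{\bar u(x_r,T^*+s)-\bar u(x_r,T^*)}s\ge\ell+o(1)-C(s+r).
$$
As $r\downarrow0$, the points $x_r$ converge to $y$, and the lower bound follows.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thmbsde}}\\
For $T<T^*$, It\^o's formula shows that
$$
Y_t=u(T-t\wedge\tau,X_{t\wedge\tau}),\qquad Z_t=\nabla u(T-t,X_t)1_{\{t<\tau\}}
$$
is a solution. Two solutions with bounded $Z$ solve the same Lipschitz BSDE and therefore agree. Since $\cO$
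is connected, the process $(t,X_t)$ visits every open subset of $(0,T)\times\cO$ before $\tau$ with positive
probability, and it does so for a positive length of time. This gives the formula for $\norm Z_\infty$ in a).
The asymptotics in b) then follow from \eqref{rate1}. For $T=T^*$ the same pair is still a solution. Indeed,
$X$ starts in the interior, so $Z$ is bounded along almost every path by Lemma \ref{lembasic}(iii).

Now let $h\in\cN$ and $T>T^*$, and suppose that $(Y,Z)$ is a solution with $Y$ bounded from below. Put
$\Delta_t:=Y_t-u_k(T-t,X_t)$ for $t\le\tau$. Then $\Delta_\tau=0$. As $g\ge g_k$ and $g_k$ is $k$-Lipschitz in
$z$, there is a predictable process $\vartheta$ with $|\vartheta|\le k$ such that
$$
d\Delta_t\le\big(Z_t-\nabla u_k(T-t,X_t)\big)\cdot(dX_t-\vartheta_t\,dt).
$$
By Girsanov's theorem, $\Delta_{\cdot\wedge\tau}$ is a local supermartingale under an equivalent measure. Being
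bounded from below, it is a supermartingale, and so it is nonnegative. Letting $k\to\infty$ gives
$Y_t\ge\bar u(T-t,X_t)$ for $t<\tau$. By continuity,
$$
0=Y_\tau\ge\bar u(T-\tau,X_\tau)\quad\text{on }\{T-\tau>T^*\},
$$
where in this proof the time variable is written first. However, by Lemma \ref{lemloss}, $\bar u>0$ on a
nonempty open subset of $(T^*,T)\times\partial\cO$. The pair $(T-\tau,X_\tau)$ belongs to this set with
positive probability, which is a contradiction.

For the last assertion of the theorem, take the union of $\cN$ and the interior of $\{T^*=\infty\}$. It is open
and dense by Theorem \ref{thmmain}.c). \qed

\end{document}
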